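# The semi-classical limit of large fermionic systems: optimal rate and second-order term

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fournais, Lewin and Solovej proved that Thomas–Fermi theory gives the leading order of the energy of $N$ fermions with coupling $1/N$ and $\hbar=N^{-1/d}$. For regular external fields we show that the error per particle is $O(N^{-2/d}+N^{-1})$, which is optimal. We assume neither a sign for the interaction or its Fourier transform, nor uniqueness of the minimizer. For $d\ge3$ we allow singularities $\pm1/|x|$ and, when classical loops have measure zero, we compute the next term. This gives the Dirac–Schwinger correction for non-relativistic fermion stars and a selection rule among Thomas–Fermi minimizers. For stable minimizers, the Wigner function converges in $L^2$ at the optimal rate $\hbar^{1/3}$.

## 1. Introduction and main results

Thomas–Fermi theory replaces the $N$-body Schrödinger problem by a minimization over densities. Fournais, Lewin and Solovej [FLS] justified it in the mean-field regime for very general potentials, with no estimate of the error. Here we determine the size of the error and identify its leading term.

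#### The Hamiltonian and the Thomas–Fermi functional

Let $\hbar=N^{-1/d}$ and $\Pi=-i\hbar\nabla+A$. We denote by $E(N)$ the bottom of the spectrum of
$$H_N=\sum_{j=1}^N\big(\Pi_j^2+V(x_j)\big)+\frac1N\sum_{j<k}w(x_j-x_k)$$
on $\bigwedge^NL^2(\mathbb R^d)$. With $c_{\rm TF}=4\pi^2(d/|S^{d-1}|)^{2/d}$ and $D_w(f)=\iint w(x-y)f(x)f(y)$, set
$$T(\rho)=\frac{d\,c_{\rm TF}}{d+2}\int\rho^{1+2/d},\qquad \mathcal E(\rho)=T(\rho)+\int V\rho+\frac12D_w(\rho).$$
Let $e_{\rm TF}(\lambda)$ be the infimum of $\mathcal E$ over $\rho\ge0$ with $\int\rho=\lambda$. We write $e_{\rm TF}=e_{\rm TF}(1)$ and call $\mathcal M$ the corresponding set of minimizers. Each $\rho\in\mathcal M$ solves
$$c_{\rm TF}\rho^{2/d}=(W_\rho)_-,\qquad W_\rho=V+w*\rho-\mu,$$
for some $\mu\in\mathbb R$. Its phase space density is $m_\rho=\mathbb 1(|p+A|^2+W_\rho<0)$.

Throughout, $w$ is real and even, and $A$ is smooth with $\partial^\alpha A$ bounded for $|\alpha|\ge1$. We put $|B|^2=\sum_{j<k}(\partial_jA_k-\partial_kA_j)^2$. For $d\ge3$ we make two assumptions.

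**(H1)** $w$ is smooth outside the origin and $|\partial^\alpha w(x)|\le C_\alpha|x|^{-1-|\alpha|}$ for all $\alpha$.

**(H2)** Either $V\in C^d$ and $V\to+\infty$ at infinity (*confined case*), or $V\in C^d_b$, $V\to0$ at infinity, $\mathcal M\neq\emptyset$ and
$$\mu_0:=\sup_{0\le\lambda<1}\frac{e_{\rm TF}(1)-e_{\rm TF}(\lambda)}{1-\lambda}$$
is negative (*unconfined case*).

The condition $\mu_0<0$ says that removing particles costs energy. It holds whenever $V=0$ and $e_{\rm TF}<0$, since then $e_{\rm TF}(\lambda)\ge\lambda^2e_{\rm TF}$.

#### Convergence of $E(N)/N$: the optimal rate

**Theorem 1.1 (Optimal rate).** *Let $d\ge3$ and assume (H1) and (H2). Then*
$$\boxed{\ \Big|\frac{E(N)}N-e_{\rm TF}\Big|\le CN^{-2/d}.\ }$$
*If $d\in\{1,2\}$, $V$ is smooth and tends to $+\infty$, and $w$ is a constant plus a Schwartz function, the left side is at most $C/N$.*

For $d\le2$ the rate is optimal, because adding a constant $c$ to $w$ shifts $E(N)-Ne_{\rm TF}$ by $-c/2$. For $d\ge3$, optimality is shown in Example 1.6.

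Hypotheses like (H2) are needed. For $V=-1/|x|$ in $\mathbb R^3$, the Scott correction has order $\hbar$ per particle. For $V=w=0$ and a constant magnetic field in $\mathbb R^3$, one has $e_{\rm TF}=0$ and $E(N)/N=\hbar|B|$.

#### The second-order term

Call a potential $W$ *non-looping* if, for almost every $x$ with $W(x)<0$ and almost every $p$ on the sphere $|p+A(x)|^2=-W(x)$, the trajectory of the Hamiltonian $|p+A|^2+W$ issued from $(x,p)$ never returns to the position $x$. Define
$$\mathcal G_0(\rho)=\frac{d-2}{3d}\int|\nabla\sqrt\rho|^2+\frac{d}{12c_{\rm TF}}\int|B|^2\rho^{1-2/d},$$
$$\mathcal G(\rho)=\mathcal G_0(\rho)-\kappa c_{\rm D}\int\rho^{4/3},\qquad c_{\rm D}=\frac34\Big(\frac6\pi\Big)^{1/3}.$$
Here $\kappa=\lim_{x\to0}|x|w(x)$ if $d=3$, and $\kappa=0$ if $d\ge4$.

**Theorem 1.2 (Second-order term).** *Let $d\ge3$. Assume (H1), (H2), that $\kappa$ exists, and that $W_\rho$ is non-looping for every $\rho\in\mathcal M$. In the unconfined case, assume also that minimizing sequences for $e_{\rm TF}$ are precompact in $L^1$ (up to translations if $V=0$ and $A=0$). Then*
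$$\boxed{\ \frac{E(N)}N=e_{\rm TF}+N^{-2/d}\inf_{\mathcal M}\mathcal G+o(N^{-2/d}).\ }$$

#### Convergence of states

Let $\gamma_\Psi$ be the one-particle density matrix of $\Psi$, of trace $N$, and $\rho_\Psi$ its density. The Wigner function $\mathscr W_\Psi$ is the Weyl symbol of $\gamma_\Psi$.

Call $\rho\in\mathcal M$ *stable* if, for some $t>0$, the pair $(V-t\,w*\rho,\,(1+t)w)$ satisfies (H2) and still has $\rho$ as a minimizer. The density $\rho$ always solves the Thomas–Fermi equation of this pair, with the same $\mu$. By convexity, stability is therefore automatic when $\hat w\ge0$.

**Theorem 1.3 (Rate of convergence of states).** *Let $d\ge3$, assume (H1) and (H2), and let $\rho\in\mathcal M$ be stable. If $N$ is large, $\|\Psi\|=1$ and $\langle\Psi,H_N\Psi\rangle\le E(N)+N\epsilon_N$, then*
$$\|\mathscr W_\Psi-m_\rho\|_{L^2}\le C\big(\hbar^{1/3}+\epsilon_N^{1/4}\big),\qquad \|\rho_\Psi/N-\rho\|_{L^1}\le C\big(\hbar+\epsilon_N^{1/2}\big)|\log\hbar|^{1/2}.$$

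The exponent $1/3$ is optimal. For the isotropic oscillator with $w=0$, the Wigner function has an integrated Airy profile in a layer of width $\hbar^{2/3}$ around the Fermi surface [HZ].

When there are several minimizers, [FLS] shows that limits of ground states are mixtures over $\mathcal M$. The next result restricts the minimizers that can occur.

**Theorem 1.4 (Selection of minimizers).** *In the confined case of Theorem 1.2, let $\Psi_N$ be normalized with $\langle\Psi_N,H_N\Psi_N\rangle=E(N)+o(N\hbar^2)$. There are a subsequence and a probability measure $\mathscr P$, carried by the minimizers of $\mathcal G$ on $\mathcal M$, such that for every $k$ the $k$-particle marginal of $|\Psi_N|^2$ converges narrowly to $\int\rho^{\otimes k}\,d\mathscr P(\rho)$.*

#### Discussion and strategy of proof

**Example 1.5 (Non-relativistic stars).** Let $d=3$, $V=0$, $A=0$ and $w=-1/|x|$. Let $\rho_0$ be the Lane–Emden minimizer. In Appendix B we verify the hypotheses of Theorem 1.2 and obtain
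$$E(N)=Ne_{\rm TF}+\frac56\Big(\frac6\pi\Big)^{1/3}N^{1/3}\int\rho_0^{4/3}+o(N^{1/3}).$$

**Example 1.6 (Oscillators).** Let $d\ge3$, $w=0$, $A=0$ and $V=\sum\omega_j^2x_j^2$. The trajectory $x_j=a_j\cos(2\omega_jt+\phi_j)$ loops at time $t$ only if, for each $j$, $\omega_jt$ or $\omega_jt+\phi_j$ lies in $\pi\mathbb Z$. If $\omega_1/\omega_2\notin\mathbb Q$, this happens for a null set of phases. Theorem 1.2 then applies with $\mathcal G>0$, so the rate $N^{-2/d}$ is attained.

If all $\omega_j$ are equal, $E(N)/\hbar$ is affine in $N$ on intervals of length $\simeq N^{1-1/d}$. This is incompatible with a two-term expansion, so the condition on loops cannot be dropped.

The convergence in [FLS] was strengthened in [C1] and extended to other regimes in [LMT, FM, G]. The closest quantitative result is due to Cárdenas [C2] and builds on [CL]. It treats $d=3$, $A=0$, $C^2$ traps and repulsive interactions. For the Coulomb potential it gives the rates $\hbar^{1/84}$ and $\hbar^{1/42}$, up to logarithms, for the two norms of Theorem 1.3. For regular $w$ with $\hat w\ge0$ it gives $\hbar^{1/4}$ and $\hbar^{1/2}$. We require one more derivative of $V$.

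Terms of order $N\hbar^2$ are known for atoms and molecules [FS, I], where correlations can be controlled by the inequalities of [B, GS]. Finer expansions are known on the torus [HPR, BNPSS]. These works rely on the repulsive nature of the interaction. Our results do not cover point nuclei.

The proof has three ingredients.

1. A weak measurement of the density linearizes the long-range attraction, at a cost $\hbar N^{-1/2}$ per particle. It replaces the splitting into two species of [LY, FLS], which costs $N^{-1/2}$. Conditioning on measurements to reduce correlations is an idea from quantum information theory [BH].
2. The short-range interaction, whatever its sign, is controlled by the energy of particle–hole excitations. We use particle–hole bounds in the spirit of [HPR, C2] and the energy splitting of [R, FLLS].
3. The one-body problem requires sharp Weyl asymptotics, uniformly over potentials of limited smoothness that may have critical points at the Fermi level. Such asymptotics are classical for smooth potentials [HR, S], and microlocal results for rough ones are in [I, M]. We prove the version we need directly, using dilations.

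#### Organization of the paper

Section 2 treats the one-body problem, Section 3 the energy and Section 4 the states. We assume $d\ge3$ except in Lemma 3.3 and Section 3.5. We write $\hat f(k)=\int e^{-ik\cdot x}f$, and $\mathrm{Op}$ for the Weyl quantization.

## 2. Semi-classical analysis of the mean-field operator

Fix $0<\delta\le1$. Call $W$ *admissible* if $\|W\|_{C_b^d}$ and the volume $|\{W\le\delta\}|$ are finite. Constants $C$ depend on $d$, $\delta$, $A$ and bounds on these two quantities. Constants $C_0$ depend only on $d$, $\delta$ and bounds on $\|W\|_\infty$ and $|\{W\le\delta\}|$. Since $W$ is Lipschitz, $\{W\le\delta/2\}$ is covered by $C$ unit balls. Put
$$h=\Pi^2+W,\quad \mathsf h=|p+A|^2+W,\quad P=\mathbb 1(h<0),\quad Q=1-P,\quad m=\mathbb 1(\mathsf h<0),$$
$$\rho=(W_-/c_{\rm TF})^{d/2},\qquad \mathcal R(W)=\hbar^d\,\mathrm{Tr}\,hP-T(\rho)-\int W\rho,$$
and $\rho_P(x)=P(x,x)$.

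**Theorem 2.1 (Uniform Weyl asymptotics).** *The following hold for $\hbar\le1/C$.*

*(i) There is $\hbar'=C\hbar\ge\hbar$ such that, for $\tau\ge\hbar'$,*
$$\hbar^d\mathbb 1(|h|\le\tau)(x,x)\le C_0(\tau+\tau^{d/2}),\qquad \hbar^d\,\mathrm{Tr}\,\mathbb 1\big(-\tau\le h\le\min(\tau,\tfrac\delta4)\big)\le C_0\min(\tau,1).$$
*Moreover $\int_{W\ge\delta/2}\mathbb 1(h\le\delta/4)(x,x)\,dx=O(\hbar^\infty)$.*

*(ii) $\|\hbar^d\rho_P-\rho\|_{L^1\cap L^\infty}\le C\hbar$ and $|\mathcal R(W)|\le C\hbar^2$.*

*(iii) $\hbar^{d/2}\|P-\mathrm{Op}(m)\|_{\mathfrak S^2}\le C\hbar^{1/3}$.*

*(iv) Let $W=W_\hbar$ be uniformly admissible and converge uniformly to a non-looping $W_*$, with associated density $\rho_*$. Then $\|\hbar^d\rho_P-\rho\|_{L^1}=o(\hbar)$ and $\hbar^{-2}\mathcal R(W_\hbar)\to\mathcal G_0(\rho_*)$.*

### 2.1. The density of states near the Fermi level

We use a Morawetz inequality, as in [PV]. In units where $\hbar=1$, every $v\in D(h)$ satisfies
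$$\sup_{r\ge1}\int_{|x|\le r}\Big(\frac{|\Pi v|^2}r+\frac{|v|^2}{r^3}\Big)\le C_d\int\big(|hv|+(|\nabla W|+|B|)|v|\big)\big(|\Pi v|+|v|\big).\tag{2.1}$$
To prove it, let $a=(r^2+|x|^2)^{1/2}$. Integration by parts gives
$$\mathrm{Re}\langle hv,\,2i\nabla a\cdot\Pi v+v\Delta a\rangle=2\int\nabla^2a(\Pi v,\overline{\Pi v})-\int\Big(\frac{\Delta^2a}2+\nabla a\cdot\nabla W\Big)|v|^2+O\Big(\int|B||v||\Pi v|\Big).$$
Now use $|\nabla a|\le1$, $0\le\Delta a\le d$, $\nabla^2a\ge r^2a^{-3}$ and
$$-\Delta^2a=(d-1)(d-3)a^{-3}+6(d-3)r^2a^{-5}+15r^4a^{-7}.$$

*Proof of Theorem 2.1(i).* Measure lengths in units of $\hbar$, so that $|\nabla W|+|B|\le C\hbar$. Let $\hbar'\le\tau\le1$ and let $v$ be a unit vector in the range of $\mathbb 1(|h|\le\tau)$. By (2.1), the integral of $|e^hv|^2$ over any unit ball is at most $C_0\tau$. The diamagnetic inequality gives $|e^{-h}(x,y)|\le C_0e^{-|x-y|^2/4}$, hence $|v(x)|^2\le C_0\tau$. The supremum over $v$ is the diagonal of the projection.

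For $\tau\ge1$, use $\mathbb 1(h\le\tau)\le e^{1-h/\tau}$. The last assertion follows from Agmon's estimate and the CLR bound on the number of eigenvalues below $\delta/4$. Integrating the pointwise bound over $\{W\le\delta/2\}$ then gives the trace bound. ∎

### 2.2. Expansion of the resolvent

Fix a point, take it as the origin, and choose the gauge $A(0)=0$. Let $\sigma=\lfloor d/2\rfloor+1$ and
$$\nu(d\lambda)=\hbar^d\mathbb 1_{d\lambda}(h)(0,0),\qquad g(z)=\int\frac{d\nu(\lambda)}{(\lambda-z)^\sigma}.$$
Let $R=2\|W\|_\infty+2$ and $\Omega=(i\mathbb R\setminus\{0\})\cup\{\mathrm{Re}\,z\le0,\ |z|\ge R\}$. Put $q=|W(0)|$, $F=|\nabla W(0)|$ and, for $z\in\Omega$,
$$y=|z|,\quad s=q+y,\quad \ell=\frac sy,\quad \zeta=W(0)-z,\quad \varepsilon(y)=\frac\hbar y\Big(1+\sqrt s+\frac F{\sqrt s}\Big).$$
Then $|\zeta|\simeq s$ and $\mathrm{dist}(z,\mathrm{spec}\,h)\ge y/2$. Also, $\ell$ is non-increasing in $y$, and $\varepsilon(ty)\le t^{-1/2}\varepsilon(y)$ for $t\ge1$. Define $y_0$ by $\varepsilon(y_0)=\varepsilon_0$, a small constant fixed below. Note that $y_0\le C\hbar^{2/3}$.

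With primes denoting derivatives with respect to $W(0)$, let
$$g_0=\int\frac{dp}{(2\pi)^d(p^2+\zeta)^\sigma},\qquad g_2=-\frac{F^2}{12}g_0'''-\frac{\Delta W(0)+|B(0)|^2}6g_0''.$$

**Lemma 2.2.** *For $z\in\Omega$ with $y\ge y_0$, we have $\nu([-y,y])\le Cs^{d/2-1}y$ and*
$$|g-g_0|\le Cs^{d/2-1}y^{1-\sigma}\varepsilon^2,\qquad |g-g_0-\hbar^2g_2|\le Cs^{d/2-1}y^{1-\sigma}\varepsilon^3.$$

*Proof.* Let $G=(h-z)^{-1}$ and $p=-i\hbar\nabla$. A *word* is an expression
$$I=\langle\delta_0,GY_1GY_2\cdots Y_{n-1}G\delta_0\rangle,$$
where each $Y_i$ has the form $f(x)$, $f(x)p_j$ or $p_jf(x)$, and at least $\sigma-1$ of the $Y_i$ equal $1$. The word is *monomial* if all the $f$ are monomials. In that case let $a$ and $b$ be its total degrees in $x$ and $p$, and put
$$\alpha=2n+a-b-d,\qquad S_I=\hbar^{a-d}s^{-\alpha/2}\ell^{\,n-1+a}.$$
Only finitely many words will occur.

*Step 1: $|I|\le CS_I$.* Measure lengths in units of $\hbar/\sqrt s$ and energies in units of $s$. Then $\hbar$ becomes $1$, $|z|=1/\ell$, $\|G\|\le2\ell$, $|W(0)|\le1$ and $|\nabla W(0)|\le\varepsilon/\ell$. Furthermore
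$$|\nabla^jW|\le C(\varepsilon/\ell)^j\quad(2\le j\le d),\qquad|\nabla^jA|\le C(\varepsilon/\ell)^j\quad(j\ge1).\tag{2.2}$$
With $\omega=\langle\varepsilon_0x/\ell\rangle$, this gives $|W|\le C\omega^2$, $|\nabla W|\le C\omega/\ell$ and $|A|\le C\omega$.

Let $u=Gf$ and $M\in\mathbb R$. Testing the equation with $\omega^{2M-2}u$ gives $\|\omega^{M-1}\Pi u\|\le C(\|\omega^Mu\|+\|\omega^Mf\|)$. Hence
$$\|[h,\omega^M]u\|\le C\varepsilon_0\ell^{-1}\big(\|\omega^Mu\|+\|\omega^Mf\|\big).$$
Now $\omega^Mu=G(\omega^Mf+[h,\omega^M]u)$. For $\varepsilon_0$ small and the finitely many $M$ used below, we get
$$\|\omega^Mu\|+\|\omega^{M-1}\Pi u\|\le C\ell\|\omega^Mf\|.$$
Let $H^k_M$ have the norm $\|\omega^Mu\|_{H^k}$. By elliptic regularity, duality and interpolation, $G:H^k_M\to H^{k+2}_{M-C}$ has norm at most $C\ell$ for $-\sigma\le k\le\sigma-2$.

The two outer resolvents of a word obey a better bound. The function $v=\omega^{M-1}u$ satisfies $\|hv\|\le C\|\omega^Mf\|$. So (2.1) gives $\int_{|x|\le1}|u|^2\le C\ell\|\omega^Mf\|^2$, and interior regularity yields
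$$|(Gf)(0)|\le C\ell^{1/2}\|f\|_{H_M^{\sigma-2}}.$$
By duality, $\|G\delta_0\|_{H_{-M}^{2-\sigma}}\le C\ell^{1/2}$.

Along a word we gain $2n$ derivatives and lose at most $n-\sigma$, which suffices to pass from $H^{-\sigma}$ to $H^\sigma$. Suppose that the coefficient of $Y_i$ and its derivatives up to order $d-1\ge\sigma$ are bounded by $\Lambda_i\omega^C$. Then
$$|I|\le C\ell^{\,n-1}\prod_i\Lambda_i.\tag{2.3}$$
For a monomial word $\prod\Lambda_i\le C\ell^a$. Undoing the scaling gives $|I|\le CS_I$.

The same bounds give $\hbar^d\|G^\sigma\delta_0\|^2\le Cs^{d/2-1}y^{1-2\sigma}$ for $z=iy$, which proves the estimate on $\nu$.

*Step 2: dilations.* We return to the original units. Let $I(\zeta;t)$ be a monomial word computed with $h-z$ replaced by
$$(p+tA(tx))^2+t^2\big(W(tx)-W(0)\big)+\zeta.$$
A dilation gives $I(\zeta;1)=t^\alpha I(t^2\zeta;t)$. The mapping properties of Step 1 allow us to differentiate at $t=1$:
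$$(2\zeta\partial_\zeta+\alpha)I=J.\tag{2.4}$$
Here $J$ is the sum of the $n$ expressions obtained from $I$ by replacing one $G$ by $GXG$, where
$$X=p\cdot A'+A'\cdot p+2A\cdot A'+2(W-W(0))+x\cdot\nabla W,\qquad A'=A+(x\cdot\nabla)A.$$
Taylor expand the coefficients to write $X=X_1+X_2+X_3$. The coefficients of $X_1$ and $X_2$ are homogeneous of degrees one and two, and $X_3$ is the remainder. By (2.2) and (2.3), inserting a term of $X_j$ multiplies the bound $S_I$ by at most $C\ell\varepsilon^j$.

We claim that for $j=0,1,2,3$, every monomial word satisfies
$$I=\sum_{i<j}\hbar^{a-d+i}I_i(\zeta)+O(S_I\varepsilon^j).\tag{2.5}$$
Here $I_0=c\,\zeta^{-\alpha/2}$ corresponds to the word with $h-z=p^2+\zeta$. Each other $I_i$ is a combination of powers $\zeta^{-\alpha'/2}$ with $\alpha'>\alpha$. Its coefficients are independent of $\hbar$ and polynomial in the derivatives of $W$ and $A$ at $0$ of order at most two.

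The case $j=0$ is Step 1. For $j\ge1$, apply the cases $j-1$ and $\max(j-2,0)$ to the words containing $X_1$ and $X_2$ respectively, and apply (2.3) to those containing $X_3$. Thus $J$ is a combination of powers $\zeta^{-\alpha'/2}$ with $\alpha'>\alpha$, plus $O(S_I\ell\varepsilon^j)$.

Write (2.4) as $\partial_\zeta(\zeta^{\alpha/2}I)=\frac12\zeta^{\alpha/2-1}J$ and integrate along the ray $\{tz:t\ge1\}\subset\Omega$. At infinity $\ell\to1$ and $\varepsilon\to0$, so the resolvent identity and the bounds of Step 1 give $\zeta^{\alpha/2}I\to\hbar^{a-d}c$. The powers integrate explicitly. The error contributes at most
$$C\hbar^{a-d}\int_y^\infty\ell(y')^{n-1+a}\varepsilon(y')^j\,\frac{dy'}{y'}\le Cs^{\alpha/2}S_I\varepsilon^j.$$
This proves (2.5).

*Step 3: the coefficients.* Apply (2.5) to $\hbar^{-d}g=\langle\delta_0,G^\sigma\delta_0\rangle$, for which $\hbar^dS_I=s^{d/2-1}y^{1-\sigma}$. At fixed $z$ we have $\varepsilon=O(\hbar)$, so the $I_i$ are the coefficients of the usual semi-classical expansion. They may be computed for smooth $W$, by a Laplace transform of the Wigner–Kirkwood formula
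$$e^{-th}(0,0)=\frac{e^{-tW(0)}}{(4\pi\hbar^2t)^{d/2}}\Big(1+\hbar^2\Big(\frac{t^3}{12}F^2-\frac{t^2}6\big(\Delta W+|B|^2\big)(0)\Big)+o(\hbar^2)\Big).$$
We find $I_0=g_0$, $I_1=0$ and $I_2=g_2$. ∎

At distances of order $\hbar$ from the real axis the classical dynamics matters. The following lemma is proved in Appendix A.

**Lemma 2.3.** *Let $W_\hbar\to W_*$ as in Theorem 2.1(iv). Assume that $W_*(0)>0$, or that $W_*(0)<0$ and almost no zero-energy trajectory issued from $0$ returns to $0$. Then every vague limit of $\nu_\hbar:=\hbar^{-1}\nu(\hbar\,\cdot)$ is a multiple of Lebesgue measure.*

### 2.3. End of the proof of Theorem 2.1

*Proof of (ii).* We use Pleijel's contour argument [P]. Let $\Gamma$ be the boundary of $\{\mathrm{Re}\,z<0,\ |z|<R\}$ and let $j\in\{0,1\}$. By the residue theorem, there is a constant $c_j$ such that for $\lambda\ge-R/2$ and $0<\tau<R$,
$$\Big|\lambda^j\mathbb 1(\lambda<0)-c_j\int_{\Gamma\cap\{|z|\ge\tau\}}\frac{z^{\sigma-1+j}}{(\lambda-z)^\sigma}\,dz\Big|\le C\tau^j\Big(1+\frac{|\lambda|}\tau\Big)^{-\sigma}.\tag{2.6}$$
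This follows by estimating the omitted segment directly, except when $j=0$ and $|\lambda|<\tau$. In that case the integrand is $(-1)^\sigma/z+O(|\lambda|/|z|^2)$ for $|z|>|\lambda|$, and the first term integrates to zero by symmetry.

Put
$$\Theta_0=\hbar^{1/3}+\sqrt q+F,\qquad\Theta_1=\hbar^{1/3}+\sqrt q+F^2/\sqrt q,$$
with $0/0=0$. For $y_0\le y\le R$ we have $s^{d/2-1}\le C\sqrt s$, $\varepsilon\le Cy_0/y$ and
$$\sqrt s\,(y\varepsilon/\hbar)^{j+1}\le C\Theta_j(y/y_0)^{1/2}.$$
Consequently, for $\tau\ge y_0$,
$$y_0^{j+1}\sqrt{q+y_0}\le C\hbar^{j+1}\Theta_j,\qquad\int_\tau^Ry^j\sqrt s\,\varepsilon^{j+2}\,dy\le C\hbar^{j+1}\Theta_j\sqrt{y_0/\tau}.\tag{2.7}$$

Integrate (2.6) against $\nu$, with $\tau=y_0$. By Lemma 2.2, summed dyadically, the error is at most $Cy_0^{j+1}\sqrt{q+y_0}$. Next replace $g$ by $g_0+j\hbar^2g_2$. This costs the integral in (2.7), plus $O(\hbar^{j+2})$ from the half-circle. Finally restore the segment $|z|\le y_0$, using
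$$y^{\sigma-1}|g_0|\le C\sqrt s,\qquad y^\sigma|g_2|\le C(s^{-1/2}+F^2s^{-3/2}).$$
Evaluating the closed contour integrals, we obtain at every point $x$
$$|\hbar^d\rho_P-\rho|\le C\hbar\Theta_0,\qquad\Big|\hbar^d(hP)(x,x)-\frac{2W\rho}{d+2}-\hbar^2\mathfrak r\Big|\le C\hbar^2\Theta_1.\tag{2.8}$$
Here $\mathfrak r=0$ where $W\ge0$, and elsewhere
$$\mathfrak r=-\tfrac1{12}|\nabla W|^2\,\partial_W^2\rho-\tfrac16(\Delta W+|B|^2)\,\partial_W\rho.$$
In particular $|\mathfrak r|\le C\Theta_1$. Note also that $\frac2{d+2}\int W\rho=T(\rho)+\int W\rho$.

Integrating $\nabla W\cdot\nabla(\mathrm{sgn}(W)|W|^{1/4})$ by parts against a cut-off gives $\int_{W\le\delta/2}|\nabla W|^2|W|^{-3/4}\le C$. Hence, for $t\le\delta/2$,
$$\int_{W\le\delta/2}\Theta_1\le C,\qquad\int_{|W|\le t}(\Theta_0+\Theta_1)\le C(\hbar^{1/3}+t^{1/4}).\tag{2.9}$$
Together with (2.8) and the last assertion of (i), this proves (ii).

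*Proof of (iv).* By interpolation, $W_\hbar\to W_*$ in $C_b^2$. Lemma 2.3 applies at almost every point where $W_*\ne0$, and at such a point $y_0\simeq\hbar$. The tails of $\nu_\hbar$ are controlled by (i). Therefore $\hbar^{\sigma-1}g(\pm it\hbar)\to0$ locally uniformly in $t>0$, and
$$\limsup_{\hbar\to0}\int(1+|\lambda|/t)^{-\sigma}d\nu_\hbar\le Ct.$$

Repeat the proof of (2.8) with $\tau=t\hbar$ and $t$ small. The error from (2.6) is $\hbar^{j+1}(O(t)+o(1))$. The contribution of $g$ on $t\hbar\le y\le\hbar/t$, and that of $g_0+j\hbar^2g_2$ on $y\le\hbar/t$, are $o(\hbar^{j+1})$. On $y\ge\hbar/t$, (2.7) gives an error $O(\sqrt t\,\hbar^{j+1})$.

The left sides of (2.8) are thus $o(\hbar)$ and $o(\hbar^2)$ at this point. By dominated convergence on $\{|W_*|\ge t\}$, (2.9) and (i), the same holds in $L^1$. Finally, an integration by parts gives, for $W=W_*$,
$$\int\mathfrak r=\frac1{12}\int|\nabla W|^2\partial_W^2\rho-\frac16\int|B|^2\partial_W\rho=\mathcal G_0(\rho_*).$$

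*Proof of (iii).* Let $b=f(\mathsf h)$, with $f$ smooth and supported in $(-\infty,\delta/2]$. In the variables $X=(x+x')/2$ and $\xi=(x-x')/\hbar$, the operator $h$ acts on the kernel of $\mathrm{Op}(b)$ as
$$\big(-i\nabla_\xi-\tfrac{i\hbar}2\nabla_X+A(X+\tfrac\hbar2\xi)\big)^2+W(X+\tfrac\hbar2\xi).$$
Expand to first order in $\hbar$. The linear term is proportional to $\{\mathsf h,b\}=0$, and Plancherel's theorem bounds the remainder:
$$\hbar^{d/2}\|h\,\mathrm{Op}(b)-\mathrm{Op}(\mathsf hb)\|_{\mathfrak S^2}\le C\hbar^2\|b\|_{H^2}.\tag{2.10}$$
Note also that $|\{|\mathsf h|\le\tau\}|\le C\tau$ for $\tau\le\delta/2$.

Suppose in addition that $f$ is supported in $[\tau,4\tau]$ and $|f^{(k)}|\le C\tau^{-k}$. Integrate the derivative of $Pe^{th}\mathrm{Op}(e^{-t\mathsf h}b)$ over $t\ge0$. By (2.10),
$$\hbar^{d/2}\|P\,\mathrm{Op}(b)\|_{\mathfrak S^2}\le C\hbar^2\int_0^\infty\tau^{-3/2}e^{-t\tau/2}dt\le C\hbar^2\tau^{-5/2}.$$
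The same bound holds for $Q\,\mathrm{Op}(b)$ when $f$ is supported in $[-4\tau,-\tau]$.

Let $0\le\chi\le1$ be smooth, equal to $1$ below $\delta/4$ and to $0$ above $\delta/2$. Then
$$P-\mathrm{Op}(m)=P\,\mathrm{Op}(1-\chi(\mathsf h))+P\,\mathrm{Op}(\chi(\mathsf h)-m)-Q\,\mathrm{Op}(m).$$
Split each of the last two symbols into dyadic pieces with $\tau\ge\hbar^{2/3}$ and a piece supported in $\{|\mathsf h|\le2\hbar^{2/3}\}$. The latter has $L^2$ norm $O(\hbar^{1/3})$. The dyadic pieces contribute $\hbar^2(\hbar^{2/3})^{-5/2}=\hbar^{1/3}$, up to a constant.

For the first term, let $0\le m_P\le1$ be the Gaussian Husimi function of $P$. Gaussian smoothing changes $\mathsf h$ by $O(\hbar)+O(\hbar)\cdot(p+A)$, with coefficients depending only on $x$. So (ii) gives
$$\int|\mathsf h||m_P-m|=\int\mathsf h\,(m_P-m)\le C\hbar.$$
The anti-Wick quantization $0\le Z\le1$ of $1-\chi(\mathsf h)$ therefore satisfies $\hbar^d\|PZ\|_{\mathfrak S^2}^2\le\hbar^d\,\mathrm{Tr}\,PZ\le C\hbar$. It differs from $\mathrm{Op}(1-\chi(\mathsf h))$ by $O(\hbar^{1-d/2})$ in $\mathfrak S^2$. ∎

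## 3. Convergence of the energy: proof of Theorems 1.1 and 1.2

### 3.1. Mean-field potentials

By (H1), $|\partial^\alpha\hat w(k)|\le C_\alpha|k|^{1-d-|\alpha|}$. The dyadic piece $w_K$ of $w$ at frequency $K$ therefore satisfies
$$|w_K(x)|\le C_MK(1+K|x|)^{-M}\quad\text{for all }M.\tag{3.1}$$
Fix a large $K_0$ and define $u$ by $\hat u=(\hat w)_-\mathbb 1(|k|\le K_0)$. By the Hausdorff–Young inequality, $w$ and $u$ are bounded in $L^{1+d/2}+(L^{2d}\cap L^\infty)$, uniformly in $K_0$. Likewise, the function $u_>$ with Fourier transform $(\hat w)_-\mathbb 1(|k|>K_0)$ tends to $0$ in $L^{1+d/2}$ as $K_0\to\infty$. In this section, constants $C_0$ do not depend on $K_0$.

In the confined case $\mu_0<\infty$, as one sees by normalizing a minimizer of mass $\lambda\ge1/2$. In both cases we fix $\mu_*$ with $\mu_0<\mu_*<\lim_\infty V$. For a probability density $\eta$, and for $\rho\ge0$ with $\int\rho\le1$, let
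$$\mathcal F_\eta(\rho)=\mathcal E(\rho)+\frac12D_u(\rho-\eta)+\mu_*\Big(1-\int\rho\Big).$$
By the definition of $\mu_0$,
$$\mathcal F_\eta(\rho)\ge e_{\rm TF}+\frac12D_u(\rho-\eta)+(\mu_*-\mu_0)\Big(1-\int\rho\Big).\tag{3.2}$$

In the unconfined case put $\tilde V=V$. In the confined case, take a large constant $M_0$ and choose $\tilde V\in C_b^d$ with $\min(V,M_0)\le\tilde V\le V$.

**Lemma 3.1.** *Let $\|\eta\|_{1+2/d}\le C_0$, and let $K_0$ and $M_0$ be large. Then $\mathcal F_\eta$ has a minimizer $\rho$, and $\tilde V=V$ on its support. It solves $c_{\rm TF}\rho^{2/d}=W_-$, where*
$$W=\tilde V+w*\rho+u*(\rho-\eta)-\mu,\qquad\mu\le\mu_*,\qquad(\mu_*-\mu)\Big(1-\int\rho\Big)=0.$$
*The potential $W$ is admissible. The numbers $\delta$ and $M_0$, and the bounds on $\|W\|_\infty$ and $|\{W\le\delta\}|$, are independent of $\eta$ and $K_0$. The norm $\|W\|_{C^d_b}$ is bounded in terms of $\|u*(\rho-\eta)\|_{C_b^d}$, hence in terms of $K_0$. The same conclusions hold for $\rho\in\mathcal M$, with $u=0$.*

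*Proof.* Since $\mathcal F_\eta(0)\le C_0$, we may restrict to $\|\rho\|_{1+2/d}\le C_0$. Existence is standard in the confined case. In the unconfined case, split a minimizing sequence into a tight part and a part $\rho''$ that leaves every compact set. Their mutual interaction tends to zero. Up to $o(1)$, the second part contributes at least
$$|\mu_*|\int\rho''-\tfrac12D_{u_>}(\rho'')\ge\big(|\mu_*|-C_0\|u_>\|_{1+d/2}\big)\int\rho''\ge0.$$
Hence the weak limit is a minimizer.

The Euler–Lagrange equation is the stated one, with $V$ in place of $\tilde V$. The convolutions in it are bounded by $C_0$. So is $\mu$, since either $\mu=\mu_*$ or $\rho\neq0$. For $M_0$ large we may therefore replace $V$ by $\tilde V$.

In the confined case, $\{W\le1\}\subset\{V\le M_0-1\}$ is bounded. In the unconfined case take $\delta=\min(1,|\mu_*|/4)$. The volume bound then follows from $V\to0$ and Chebyshev's inequality, since the convolutions are bounded in $L^{1+d/2}+L^{2d}$.

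By (3.1), convolution with $w$ gains $d-1$ derivatives in the Hölder–Zygmund scale. Starting from $\rho\in L^1\cap L^\infty$, we obtain successively $W\in C^{1,1/2}$, $\rho\in C^{1,1/2}$ and $w*\rho\in C_b^d$.

Finally, (3.2) shows that every $\rho\in\mathcal M$ minimizes the functional with $u=0$. ∎

### 3.2. Upper bound using Hartree–Fock theory

We first evaluate the exchange energy $\mathcal X(P)=\frac1{2N^2}\iint w(x-y)|P(x,y)|^2$. With $k(X,\xi)=\hbar^dP(X+\hbar\xi/2,X-\hbar\xi/2)$,
$$\mathcal X(P)=\frac{\hbar^{d-1}}2\iint\hbar w(\hbar\xi)\,|k(X,\xi)|^2\,dX\,d\xi.$$
Theorem 2.1(i) bounds $\iint|k|^2$ and $\sup_\xi\int|k|^2dX$. Since $|\hbar w(\hbar\xi)|\le C/|\xi|$, we get $\mathcal X(P)=O(\hbar^{d-1})$. Moreover, the regions $|\xi|<1/r$ and $|\xi|>r$ contribute $O(1/r)$ to the double integral.

Suppose that $W\to W_*$ uniformly. By Theorem 2.1(iii), $|k|$ converges in $L^2$ to $|(2\pi)^{-d}\int_{p^2<-W_*(X)}e^{ip\cdot\xi}dp|$. For $d=3$, Dirac's formula for the free Fermi gas then gives
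$$\hbar^{-2}\mathcal X(P)\to\kappa c_{\rm D}\int\rho_*^{4/3}.\tag{3.3}$$
For $d\ge4$ this holds trivially, with $\kappa=0$.

**Proposition 3.2 (Upper bound).** *We have $E(N)/N\le e_{\rm TF}+C\hbar^2$. If $\kappa$ exists, $\rho\in\mathcal M$ and $W_\rho$ is non-looping, then $E(N)/N\le e_{\rm TF}+\hbar^2\mathcal G(\rho)+o(\hbar^2)$.*

*Proof.* Take $\rho\in\mathcal M$ and $W$ as in Lemma 3.1. Applying Theorem 2.1(ii) to $W\pm C'\hbar$ with $C'$ large shows that the $N$-th eigenvalue of $h$ is $O(\hbar)$. Let $\tilde P$ project onto the first $N$ eigenfunctions. With $\tilde V$ in place of $V$, the energy per particle of the corresponding Slater determinant $\Psi$ is
$$e_{\rm TF}+\mathcal R(W)+\frac1N\mathrm{Tr}\,h(\tilde P-P)+\frac12D_w\Big(\frac{\rho_{\tilde P}}N-\rho\Big)-\mathcal X(\tilde P).$$

Up to a sign, $\tilde P-P$ is a projection of rank $|N-\mathrm{Tr}\,P|$, dominated by $\mathbb 1(|h|\le C\hbar)$. Also $|D_w(f)|\le C\|f\|_1(\|f\|_1+\|f\|_\infty)$. By Theorem 2.1, the third and fourth terms are $O(\hbar^2)$, and $o(\hbar^2)$ in the non-looping case. The estimates on $\mathcal X$ apply to $\tilde P$, since $\rho_{\tilde P}\le CN$ and $\|\tilde P-P\|_{\mathfrak S^2}^2=O(N\hbar)$.

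It remains to restore $V$ in the confined case. Take a smooth partition $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ on $\{W\le\delta\}$ and $\chi_1$ supported in $\{V<M_0\}$. Let $J=\prod_j\chi_1(x_j)$ and $J'=\sqrt{1-J^2}$. Both $J'^2$ and $|\nabla J|^2+|\nabla J'|^2$ are bounded by $C\sum_j\mathbb 1(W(x_j)\ge\delta)$, whose expectation is $O(\hbar^\infty)$. The Hamiltonian with $\tilde V$ is bounded below by $-CN$. By the IMS formula, replacing $\Psi$ by $J\Psi/\|J\Psi\|$ raises the energy by at most $O(\hbar^\infty)$, and $V=\tilde V$ on the support of $\chi_1$. ∎

### 3.3. A priori estimates

Let $\varrho=N^{-1}\sum_j\delta_{x_j}$ be the empirical measure. For a normalized fermionic state $\Phi$, write $\langle\cdot\rangle$ for expectations in $\Phi$ and $\eta=\rho_\Phi/N=\langle\varrho\rangle$. Define
$$\mathcal A(\Phi)=\frac{\langle H_N\rangle}N+\frac12\big\langle D_u(\varrho-\eta)\big\rangle\ \ge\ \frac{E(N)}N.$$

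**Lemma 3.3 (Weak measurement).** *Let $d\ge1$, $\hat u\ge0$ and $\int\hat u(k)(1+k^2)^{d+1}dk<\infty$. For each normalized fermionic $\Psi$ of finite energy, there is a random normalized fermionic state $\Phi_Y$ such that*
$$\mathbb E|\Phi_Y|^2=|\Psi|^2,\qquad\mathbb E\,\mathcal A(\Phi_Y)\le\frac{\langle\Psi,H_N\Psi\rangle}N+C_u\frac\hbar{\sqrt N}.$$

*Proof.* Let $f=ce^{-|x|}$ be a probability density, so that $|\nabla f|=f$ and $\hat f=(1+k^2)^{-(d+1)/2}$. Draw $X=(x_1,\dots,x_N)$ with law $|\Psi|^2$. Then draw $Y=(y_1,\dots,y_L)$ with conditional density
$$\pi(Y|X)=\prod_{l=1}^L(f*\varrho)(y_l).$$
This is symmetric in the $x_j$. Hence $\Phi_Y$, the normalization of $\sqrt{\pi(Y|\cdot)}\,\Psi$, is fermionic, and $|\Phi_Y|^2$ is the law of $X$ given $Y$.

By the IMS formula, the mean energy exceeds that of $\Psi$ by $\hbar^2$ times the mean of
$$\sum_j\int|\nabla_{x_j}\sqrt\pi|^2dY=\frac L4\int\frac{N^{-2}\sum_jf(y-x_j)^2}{f*\varrho(y)}\,dy\le\frac L4.$$

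Given $X$, the variable $(L\hat f(k))^{-1}\sum_le^{-ik\cdot y_l}$ has mean $\hat\varrho(k)$ and variance at most $1/(L\hat f(k)^2)$. The conditional expectation given $Y$ is the best quadratic estimator of $\hat\varrho(k)$, so
$$\mathbb E\,\mathrm{Var}\big(\hat\varrho(k)\,|\,Y\big)\le(1+k^2)^{d+1}/L.$$
Integrate against $\hat u$. The total error is at most $\hbar^2L/(4N)+C_u/L$, and we take $L=\lceil\sqrt N/\hbar\rceil$. ∎

Next let $W$ be admissible. In Fock space, write $a_x=b_x^*+c_x$, where $c_x=a(Q\delta_x)$ annihilates a particle and $b_x=a^*(P\delta_x)$ annihilates a hole. The number of excitations and their energy are the commuting non-negative operators
$$\mathcal N=\int(b_x^*b_x+c_x^*c_x)\,dx,\qquad\mathbb H=d\Gamma(h)-\mathrm{Tr}\,hP.$$
An excitation in a mode where $h=\lambda$ contributes $|\lambda|$ to $\mathbb H$. Put
$$\theta=\frac{d^2}{d+2},\qquad\beta=d-1-\theta=\frac{d-2}{d+2}>0.$$

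**Lemma 3.4 (Fluctuations).** *Let $\Phi$ be a normalized $N$-particle state and $\epsilon=\langle\mathbb H\rangle/N+\hbar'^2$. For $\xi\in\{b,c\}$, $r>0$ and $1\le K\le1/\hbar$,*
$$\langle\mathcal N^2\rangle\le C_0N^2\epsilon,\tag{3.4}$$
$$\iint_{|x-y|\le r}\|\xi_x\xi_y\Phi\|^2\,dx\,dy\le C_0N^2r^{d-\theta}\epsilon,\tag{3.5}$$
$$\int_{|k|\le K}\big\langle|\hat\varrho(k)-\hat\rho_P(k)/N|^2\big\rangle\,dk\le C_0\big(K^\theta\epsilon+(\hbar K)^d\big).\tag{3.6}$$

*Proof.* By Theorem 2.1(i), $\mathcal N\le C_0N\tau+\mathbb H/\tau$ for $\hbar'\le\tau\le\delta/4$. This extends to larger $\tau$, since $\mathcal N\le N+\mathrm{Tr}\,P\le C_0N$. Optimizing $\tau$ on the joint spectrum gives (3.4).

Given $\tau\ge\hbar'$, split $\xi=\xi^<+\xi^>$ according to $|h|\le\tau$ or $|h|>\tau$. Then $\|\xi_x^<\|^2\le C_0N(\tau+\tau^{d/2})$. For holes the second term may be dropped, since $h\ge-C_0$.

For $r\ge1$, (3.5) follows from (3.4). For $r<1$ we may assume $\mathcal N\Phi=n\Phi$, because the operators involved commute with $\mathcal N$. Let $t=n/N+\hbar'\le C_0$ and $\tau=\Lambda t$ with $\Lambda\ge1$. Splitting $\xi_x$, we bound the left side of (3.5) by
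$$C_0r^dN\Lambda^{d/2}t\,n+\frac{2n\langle\mathbb H\rangle}\tau\le C_0N^2\big(r^d\Lambda^{d/2}+\Lambda^{-1}\big)\epsilon.$$
The choice $\Lambda=r^{\theta-d}$ gives (3.5).

For (3.6), write
$$N\hat\varrho(k)-\hat\rho_P(k)=\int e^{-ik\cdot x}(c_x^*c_x-b_x^*b_x)\,dx+Z_k+Z_{-k}^*,\qquad Z_k=\int e^{-ik\cdot x}b_xc_x\,dx.$$
Normal ordering gives
$$\int e^{-k^2/K^2}\Big\|\int e^{-ik\cdot x}\xi_x^*\xi_x\Phi\,dx\Big\|^2dk\le CK^d\iint e^{-K^2|x-y|^2/4}\|\xi_x\xi_y\Phi\|^2+CK^d\langle\mathcal N\rangle.$$
By (3.5), this is at most $C_0(N^2K^\theta\epsilon+NK^d)$. Since $[Z_k,Z_k^*]\le\mathrm{Tr}\,P\le C_0N$, it remains to bound $\int_{|k|\le K}\|Z_k\Phi\|^2$.

Split the holes at $\tau=\Lambda\hbar'$, and accordingly $Z_k=Z_k^<+Z_k^>$. By Plancherel's theorem and (3.4),
$$\int\|Z_k^<\Phi\|^2dk=(2\pi)^d\int\|b_x^<c_x\Phi\|^2dx\le C_0N\tau\langle\mathcal N\rangle\le C_0N^2\Lambda\epsilon.$$
In terms of the eigenpairs $(\lambda_j,\psi_j)$ of $h$,
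$$Z_k^>=\sum_{\lambda_j<-\tau}a^*(\psi_j)\,a(Qe^{ik\cdot x}\psi_j).$$
For $|k|\le K$ we have $|\lambda_j|\,\|Qe^{ik\cdot x}\psi_j\|\le\|[h,e^{ik\cdot x}]\psi_j\|\le C_0\hbar K$. The Cauchy–Schwarz inequality and Theorem 2.1(i) give
$$\|Z_k^>\Phi\|^2\le C_0\hbar^2K^2\langle\mathbb H\rangle\sum_{\lambda_j<-\tau}|\lambda_j|^{-3}\le C_0N^2K^2\Lambda^{-2}\epsilon.$$
The total is at most $C_0N^2(\Lambda+K^{d+2}\Lambda^{-2})\epsilon$. Take $\Lambda=K^{(d+2)/3}$ and note that $(d+2)/3\le\theta$ for $d\ge3$. ∎

### 3.4. Lower bound and end of the proof for $d\ge3$

Let $\Phi$ be normalized with $\mathcal A(\Phi)\le e_{\rm TF}+1$. The Lieb–Thirring inequality, which holds with magnetic fields, gives $\|\eta\|_{1+2/d}\le C_0$ as in [FLS, Lemma 3.4]. Let $\rho$ and $W$ be associated with $\eta$ by Lemma 3.1.

**Proposition 3.5 (Lower bound).** *For $K_0$ large and fixed, uniformly in $\Phi$ as $N\to\infty$,*
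$$\mathcal A(\Phi)\ge\mathcal F_\eta(\rho)+\mathcal R(W)-\mathcal X(P)+\frac{\langle\mathbb H\rangle}{2N}-CK_0^{-\beta}\hbar^2-o(\hbar^2).\tag{3.7}$$
*The constant $C$ depends on $K_0$ only through $\|W\|_{C_b^d}$.*

*Proof.* Let $K_1=1/(K_0\hbar)$. Write $w=w^\flat+w^\sharp$ with $\widehat{w^\flat}=\hat w\,\chi(\cdot/K_1)$, where $0\le\chi\le1$ is smooth and radial, equals $1$ for $|k|\le1$ and vanishes for $|k|\ge2$. By (3.1),
$$\|w^\flat\|_\infty\le C_0K_1,\qquad|w^\sharp(x)|\le C_M|x|^{-1}(1+K_1|x|)^{-M},\qquad\int w^\sharp=0.$$
Thus $\|w^\sharp\|_1=O(\hbar^{d-1})$. Since $\rho$ is Lipschitz, also $\|w^\sharp*\rho\|_\infty=O(\hbar^d)$.

We use the two identities
$$\frac1{N^2}\sum_{j<k}w^\flat(x_j-x_k)=\frac12D_{w^\flat}(\varrho)-\frac{w^\flat(0)}{2N},$$
$$\langle D_u(\varrho-\eta)\rangle=\langle D_u(\varrho-\rho)\rangle-D_u(\rho-\eta).$$
Expand $D_{w^\flat}(\varrho)$ around $\rho$, and use $V\ge\tilde V$ and Lemma 3.1. This gives
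$$\begin{aligned}\mathcal A(\Phi)\ge{}&\mathcal F_\eta(\rho)+\mathcal R(W)+\frac{\langle\mathbb H\rangle}N+\frac12\big\langle D_{w^\flat+u}(\varrho-\rho)\big\rangle\\&+I^\sharp-\frac{w^\flat(0)}{2N}-2\|w^\sharp*\rho\|_\infty,\end{aligned}\tag{3.8}$$
where $I^\sharp=\frac1{2N^2}\iint w^\sharp(x-y)\|a_xa_y\Phi\|^2$.

*Frequencies below $2K_1$.* The Fourier transform of $w^\flat+u$ is non-negative for $|k|\le K_0$ and at least $-C_0|k|^{1-d}$ elsewhere. By (3.6) and Theorem 2.1(ii), summing over dyadic $K\in[K_0,4K_1]$,
$$\begin{aligned}\big\langle D_{w^\flat+u}(\varrho-\rho)\big\rangle&\ge-C_0\sum_KK^{1-d}\big(K^\theta\epsilon+(\hbar K)^d+C\hbar^2\big)\\&\ge-C_0K_0^{-\beta}\epsilon-CK_0^{-1}\hbar^2.\end{aligned}$$

*The singular part.* Write $a_xa_y=b_x^*b_y^*+R_{xy}$. Since $\|b_x\|^2=\rho_P(x)\le C_0N$,
$$\|R_{xy}\Phi\|^2\le C_0N\big(\|c_x\Phi\|^2+\|c_y\Phi\|^2\big)+3\|c_xc_y\Phi\|^2.$$
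Use (3.4), and (3.5) summed over dyadic $r$. As $\hbar\le\sqrt\epsilon$, we get
$$N^{-2}\iint|w^\sharp|\,\|R_{xy}\Phi\|^2\le C_0\|w^\sharp\|_1\sqrt\epsilon+C_0K_1^{-\beta}\epsilon=o(1)\epsilon.$$
The same integral with $b_x^*b_y^*$ in place of $R_{xy}$ is $O(\hbar^{d-1})=O(\epsilon)$. By the Cauchy–Schwarz inequality, we may drop $R_{xy}$ from $I^\sharp$ at a cost $o(1)\epsilon$.

Normal ordering gives
$$\|b_x^*b_y^*\Phi\|^2=\rho_P(x)\rho_P(y)-|P(x,y)|^2+O\big(N\|b_x\Phi\|^2+N\|b_y\Phi\|^2\big).$$
The last term again contributes $o(1)\epsilon$. The first contributes $O(\|w^\sharp*\rho\|_\infty+\hbar\|w^\sharp\|_1)=O(\hbar^d)$, by Theorem 2.1(ii). In the second we may replace $w^\sharp$ by $w$ at a cost $C_0\|w^\flat\|_\infty/N\le C_0\hbar^2/K_0$. The same bound applies to $w^\flat(0)/N$. Therefore
$$I^\sharp-\frac{w^\flat(0)}{2N}\ge-\mathcal X(P)-C_0K_0^{-1}\hbar^2-o(1)\epsilon.$$

Since $C_0$ is independent of $K_0$, we may assume $C_0K_0^{-\beta}\le1/4$. Inserting both estimates in (3.8) proves (3.7). ∎

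*Proof of Theorem 1.1 for $d\ge3$.* Fix $K_0$. Since $\hbar/\sqrt N=o(\hbar^2)$, Lemma 3.3 provides states with
$$\mathcal A(\Phi_N)\le E(N)/N+o(\hbar^2).\tag{3.9}$$
By Proposition 3.2, Proposition 3.5 applies to them. In (3.7) we have $\mathcal F_\eta(\rho)\ge e_{\rm TF}$, while $\mathcal R$ and $\mathcal X$ are $O(\hbar^2)$. This is the lower bound, and Proposition 3.2 is the upper bound. ∎

*Proof of Theorem 1.2.* Take any sequence satisfying (3.9), with associated $\eta_N,\rho_N,W_N$. By (3.7), (3.2) and the upper bound,
$$D_u(\rho_N-\eta_N)\to0,\qquad\int\rho_N\to1,\qquad\mathcal E(\rho_N)\to e_{\rm TF}.$$
Since $\hat u\ge0$ has compact support, the Cauchy–Schwarz inequality gives $u*(\rho_N-\eta_N)\to0$ in $C_b^d$. For large $N$, the constant $C$ in (3.7) is therefore independent of $K_0$.

Every subsequence has a further subsequence along which $\rho_N\to\rho_*\in\mathcal M$ in $L^1$, after translations when these are allowed. In the unconfined case this is our assumption. In the confined case the $\rho_N$ are uniformly Lipschitz and supported in a fixed ball. The bounded multipliers $\mu_N$ then converge to that of $\rho_*$, so $W_N$ converges uniformly to a non-looping potential.

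Along this subsequence, Theorem 2.1(iv), (3.3) and (3.7) give
$$\liminf\hbar^{-2}\Big(\frac{E(N)}N-e_{\rm TF}\Big)\ge\mathcal G(\rho_*)-CK_0^{-\beta}.\tag{3.10}$$
Bound $\mathcal G(\rho_*)$ below by $\inf_{\mathcal M}\mathcal G$ and let $K_0\to\infty$. Proposition 3.2 gives the matching upper bound. ∎

### 3.5. Dimensions one and two

We may assume that $w$ is a Schwartz function. Take $\hat u=(\hat w)_-$, $v=w+u$ and $\tilde V=V$. We need the bound
$$|\mathcal R(W)|\le C/N,\tag{3.11}$$
uniformly for $W-V$ in bounded subsets of $C_b^\infty$. For $d=1$ this is the usual $O(\hbar)$ coherent state estimate. For $d=2$ we use Sobolev's theorem [S]. For smooth $A,W$ and $\varphi\in C_c^\infty$, it states that
$$\mathrm{Tr}\,\varphi h_-=(2\pi\hbar)^{-d}\iint\varphi\,\mathsf h_-+O(\hbar^{2-d}),$$
with a constant depending on local bounds for the potentials and their derivatives. Agmon's estimate removes $\varphi$.

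For the lower bound, (3.8) holds with $w^\sharp=0$, and $D_v\ge0$. Hence $\mathcal A(\Phi)\ge e_{\rm TF}-C/N$ for all $\Phi$. We conclude by Lemma 3.3, since $\hbar/\sqrt N\le1/N$.

For the upper bound, let $\rho\in\mathcal M$. Over $0\le\gamma\le1$ with $\mathrm{Tr}\,\gamma=N$, minimize the convex functional
$$\mathcal K(\gamma)=\frac1N\mathrm{Tr}(\Pi^2+V-u*\rho)\gamma+\frac12D_v(\rho')+\frac12D_u(\rho),\qquad\rho'=\rho_\gamma/N.$$
It dominates the Hartree energy $\frac1N\mathrm{Tr}(\Pi^2+V)\gamma+\frac12D_w(\rho')$. For a non-negative interaction, the ground state energy is at most the Hartree–Fock energy of any such $\gamma$ [L]. Applied to $w+\|w\|_\infty$, this gives $E(N)/N\le\mathcal K(\gamma)+C/N$.

The minimizer satisfies $\mathrm{Tr}\,h\gamma=\mathrm{Tr}\,hP$ for $W=V-u*\rho+v*\rho'-\mu$, where the Fermi level $\mu$ is bounded by Weyl's law. By (3.11), $N^{-1}\mathrm{Tr}\,hP\le T(\rho)+\int W\rho+C/N$. Therefore
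$$\mathcal K(\gamma)\le\mathcal E(\rho)-\tfrac12D_v(\rho'-\rho)+C/N\le e_{\rm TF}+C/N.$$
This completes the proof of Theorem 1.1. ∎

## 4. Convergence of states: proof of Theorems 1.3 and 1.4

### 4.1. Stable minimizers: proof of Theorem 1.3

Let $H_N^t$ and $\mathcal E^t$ correspond to $(V-t\,w*\rho,(1+t)w)$. Then
$$(1+t)H_N-H_N^t=t\sum_j(\Pi^2+V+w*\rho)_j,$$
$$(1+t)\mathcal E(\rho)-\mathcal E^t(\rho)=t\Big(T(\rho)+\int(V+w*\rho)\rho\Big).$$
Apply the upper bound of Theorem 1.1 to $H_N$ and the lower bound to $H_N^t$. With $\gamma=\gamma_\Psi$ and $W=\tilde V+w*\rho-\mu$, we get
$$N^{-1}\mathrm{Tr}\,h\gamma\le T(\rho)+\int W\rho+C(\hbar^2+\epsilon_N).$$
Theorem 2.1(ii) and (3.4) then give
$$\langle\mathbb H\rangle\le CN(\hbar^2+\epsilon_N),\qquad\langle\mathcal N\rangle\le CN(\hbar+\epsilon_N^{1/2}).$$
Since $\|\gamma-P\|_{\mathfrak S^2}^2\le\langle\mathcal N\rangle$, the bound on the Wigner function follows from Theorem 2.1(iii).

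For the density, use $\|\gamma-P\|_{\mathfrak S^1}\le\langle\mathcal N\rangle+2\|P\gamma Q\|_{\mathfrak S^1}$. Since $P\gamma Q\gamma P\le P(1-\gamma)P$, the Cauchy–Schwarz inequality and Theorem 2.1(i) give
$$\|P\gamma Q\|_{\mathfrak S^1}^2\le\mathrm{Tr}\Big(\frac P{|h|+\hbar}\Big)\,\langle\mathbb H+\hbar\mathcal N\rangle\le CN^2|\log\hbar|\,(\hbar^2+\epsilon_N).$$
Theorem 2.1(ii) concludes the proof. ∎

### 4.2. Several minimizers: proof of Theorem 1.4

By Lemma 3.1, the elements of $\mathcal M$ are uniformly Lipschitz and supported in a fixed ball. So $\mathcal M$ is compact and $\mathcal G$ is lower semi-continuous on it. The sets
$$\mathcal M_{K_0}=\big\{\rho\in\mathcal M:\ \mathcal G(\rho)\le\min_{\mathcal M}\mathcal G+CK_0^{-\beta}\big\},$$
with $C$ as in (3.10), are compact and decrease to the set of minimizers of $\mathcal G$.

Fix $K_0$ and apply Lemma 3.3 to $\Psi_N$. Since $\mathcal A\ge E(N)/N$, Markov's inequality shows that $\Phi_Y$ satisfies (3.9) outside a set of $Y$ of probability $o(1)$.

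Take any sequence of such states. By (3.10) and Theorem 1.2, all limit points of the associated $\rho_N$ lie in $\mathcal M_{K_0}$. By (3.7), $\langle\mathbb H\rangle/N\to0$. Then (3.6) and Theorem 2.1(ii) give
$$\int_{|k|\le K}\langle|\hat\varrho-\hat\rho_N|^2\rangle\,dk\to0\quad\text{for every }K.$$
So the narrow distance from $\varrho$ to $\mathcal M_{K_0}$ tends to zero in probability, uniformly over these states. Averaging over $Y$ gives the same statement under $|\Psi_N|^2$.

The laws of $\varrho$ are therefore tight. Every limit $\mathscr P$ is carried by $\mathcal M_{K_0}$ for all $K_0$, hence by the minimizers of $\mathcal G$. Finally, the $k$-particle marginal of $|\Psi_N|^2$ differs from the expectation of $\varrho^{\otimes k}$ by $O(k^2/N)$ in total variation. ∎

## Appendix A. Proof of Lemma 2.3

We use semi-classical measures for a Helmholtz equation with a concentrated source, as in [BCKP]. For $t>0$ let
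$$\varphi=\hbar^{d/2}e^{-h}\delta_0,\qquad v_\pm=(h\mp it\hbar)^{-1}\varphi,\qquad u_\pm=\sqrt\hbar\,v_\pm.$$
By Theorem 2.1(i), $\|u_\pm\|+\|\Pi u_\pm\|\le C$. Along a sequence where $\nu_\hbar\to\nu_*$,
$$\langle u_-,u_+\rangle\to\int(\lambda-it)^{-2}\,d\nu_*(\lambda).$$
It suffices to show that this limit vanishes for large $t$. Indeed, the regularized Stieltjes transform of $\nu_*$ is then constant in the upper half-plane, so $\nu_*$ is a multiple of Lebesgue measure.

Let $\mathfrak m_\pm$ be semi-classical measures of $u_\pm$, and let $\mathsf h=|p+A|^2+W_*$. Since $\|hu_\pm\|\to0$, these measures are carried by the compact set $\{\mathsf h=0\}$. No mass is lost, because $W_\hbar\ge\delta/2$ outside a fixed ball and $\|\Pi u_\pm\|\le C$.

For real $b\in C_c^\infty(\mathbb R^{2d})$, take the expectation of $\frac i\hbar[h,\mathrm{Op}(b)]$ in $u_\pm$. With $H_{\mathsf h}$ the Hamiltonian vector field, this gives
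$$\int(H_{\mathsf h}b\mp2tb)\,d\mathfrak m_\pm=-2\lim\mathrm{Im}\langle\mathrm{Op}(b)\varphi,v_\pm\rangle.\tag{A.1}$$

To study the right side, measure lengths in units of $\hbar$. Then $\varphi$ obeys a uniform Gaussian bound and converges to $\varphi_0=e^{\Delta-W_*(0)}\delta_0$. Also $\mathrm{Op}(b)\varphi\to b(0,-i\nabla)\varphi_0$ in every polynomially weighted $L^2$ space.

Let $\mathcal S$ be the left side of (2.1) for $v_\pm$. That inequality gives
$$\mathcal S\le C\hbar\big(\|v_\pm\|^2+\|\Pi v_\pm\|^2\big)+C\sqrt{\mathcal S},$$
so $\mathcal S\le C$. Along a subsequence, $v_\pm\rightharpoonup\psi_\pm$ in $L^2(\langle x\rangle^{-4}dx)$, with
$$(-\Delta+W_*(0))\psi_\pm=\varphi_0,\qquad\sup_{r\ge1}\frac1r\int_{|x|\le r}|\nabla\psi_\pm|^2<\infty.$$

If $W_*(0)>0$, then $\psi_\pm=(-\Delta+W_*(0))^{-1}\varphi_0$, and the right side of (A.1) vanishes.

If $W_*(0)<0$, let $\Sigma=\{p^2=-W_*(0)\}$. The function $\psi_\pm-(-\Delta+W_*(0)-i0)^{-1}\varphi_0$ has Fourier transform supported in $\Sigma$, and its gradient obeys the same growth bound. A tempered $f$ with $\int_{|x|\le r}|f|^2=O(r)$ and $\hat f$ supported in a sphere is the Fourier transform of an $L^2$ density on that sphere [H, Theorem 7.1.27]. The principal value part of the resolvent does not contribute to the imaginary part in (A.1). The right side of (A.1) therefore equals
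$$\int_\Sigma b(0,p)\,j_\pm(p)\,dS(p)$$
for some $j_\pm\in L^2(\Sigma)$ independent of $b$.

Let $\phi_\tau$ be the classical flow and $b_0\in C_c^\infty$. For $t$ large, $b=\int_0^\infty e^{-2t\tau}b_0\circ\phi_{\pm\tau}\,d\tau$ is $C^1$ near $\{\mathsf h=0\}$. By approximation it may be inserted in (A.1). This gives $\mathfrak m_\pm=0$ if $W_*(0)>0$, and otherwise
$$\int b_0\,d\mathfrak m_\pm=\mp\int_0^\infty e^{-2t\tau}\int_\Sigma b_0\big(\phi_{\pm\tau}(0,p)\big)\,j_\pm(p)\,dS(p)\,d\tau.$$
Thus $\mathfrak m_+$ is carried by points whose future never reaches the position $0$, while $\mathfrak m_-$ is carried by points whose future does. The two measures are mutually singular, and hence $\langle u_-,u_+\rangle\to0$. ∎

## Appendix B. Proof of Example 1.5

By scaling, $e_{\rm TF}(\lambda)=\lambda^{7/3}e_{\rm TF}$ with $e_{\rm TF}<0$, so $\mu_0<0$. Up to translations, minimizing sequences are precompact [Li] and there is a unique minimizer $\rho_0$, which is radial and decreasing [LY]. The function $\phi=-W_{\rho_0}$ satisfies
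$$-\Delta\phi=4\pi\rho_0,\qquad\rho_0=\phi_+^{3/2}/(6\pi^2).$$
It is analytic where it is positive, and $\phi'<0$ for $r>0$.

Let $U(r)=r^2\phi(r)$ and $\xi=4\pi r^2\rho_0/\phi$. At a critical point of $U$ with $U>0$, one computes $(r\partial_r)^2U=-(2+\xi)U$. There is thus only one such point, a non-degenerate maximum. At this point
$$2\phi=-r\phi'=\frac1r\int_{|x|\le r}\rho_0>\frac{4\pi}3r^2\rho_0,$$
so $\xi<6$.

For a zero-energy orbit with angular momentum $0<J<\sqrt{\max U}$, the angle between pericenter and apocenter is
$$\vartheta(J)=\int_{U>J^2}\frac{J\,dr}{r\sqrt{U(r)-J^2}}.$$
It is analytic in $J$, since the turning points are simple. It tends to $\pi/2$ as $J\to0$, and to $\pi\sqrt{2/(2+\xi)}>\pi/2$ at the circular orbit. Hence $\vartheta(J)/\pi$ is irrational for all but countably many $J$.

For such a $J$, start at angle $\vartheta_0$ from the pericenter. The orbit returns to its initial radius after turning by an angle $2n\vartheta$ with $n\ge1$, or $2n\vartheta-2\vartheta_0$ with $n\ge0$. One of these lies in $2\pi\mathbb Z$ only for countably many $\vartheta_0$. So $W_{\rho_0}$ is non-looping.

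Finally, an integration by parts gives
$$\frac19\int|\nabla\sqrt{\rho_0}|^2=\frac1{48\pi^2}\int\phi_+^{1/2}(-\Delta\phi)=\frac{c_{\rm D}}9\int\rho_0^{4/3}.$$
Since $\kappa=-1$, we obtain $\mathcal G(\rho_0)=\frac{10}9c_{\rm D}\int\rho_0^{4/3}$, which is the stated coefficient. ∎
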